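\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pvd}{pvd}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sk}{sk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Triangulated categories with cluster tilting objects]
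{A general classification of triangulated categories with cluster tilting objects using self-dual resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Hom-finite dg enhanced triangulated categories with a $d$-cluster tilting object over an algebraically closed field. No periodicity or Calabi--Yau property is assumed. Apart from semisimple factors, such a category is determined by the part of the derived endomorphism algebra in degrees $1-d,\dots,0$, and we say exactly which dg algebras occur. For $d=2$ the classification takes the form of self-dual four-term complexes of projective bimodules, which generalize periodic resolutions. This characterizes the endomorphism algebras of $2$-cluster tilting objects in algebraic triangulated categories. Finally, we show that one Jacobian algebra can belong to uncountably many inequivalent generalized cluster categories.
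\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ and an integer $d\geq1$. There are two main sources of $(d+2)$-angulated categories. Geiss, Keller and Oppermann obtained them from $d$-cluster tilting objects $M$ with $\Sigma^dM\cong M$ \cite{GKO}. Amiot \cite{Am1} for $d=1$, and Lin \cite{L} for all $d$, obtained them from periodic resolutions: if $\Lambda$ is a finite-dimensional algebra with an exact sequence of bimodules
\begin{equation}\label{periodic}
0\to{}_1\Lambda_\sigma\to X_{d+1}\to\cdots\to X_0\to\Lambda\to0
\end{equation}
in which the $X_i$ are projective, then $\proj\Lambda$ is $(d+2)$-angulated. The derived Auslander--Iyama correspondence of Muro \cite{Mu} and Jasso--Muro \cite{JM} joins the two. It says that the algebras in \eqref{periodic} are the endomorphism algebras of such objects $M$, and that $\Lambda$ and $\sigma$ determine the ambient dg enhanced category.

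Most cluster tilting objects, including most of those in cluster theory, do not satisfy $\Sigma^dM\cong M$. Jasso and Muro point out that their theorem does not carry over to them. Indeed, for $d>2$ every basic algebra is the endomorphism algebra of a $d$-cluster tilting object, and the algebra need not determine the category \cite{La}. The known structure theorems, such as those of Keller--Reiten \cite{KR} and Keller--Liu \cite{KL}, rely on Calabi--Yau hypotheses. Even for $2$-Calabi--Yau categories it has been an open question, as far as we know, whether the endomorphism algebra of a $2$-cluster tilting object determines the category; see the survey \cite{Am3}.

The first aim of this paper is to extend the correspondence to all cluster tilting objects. The second is to answer this question.

A \emph{$d$-cluster tilting pair} $(\cA,M)$ consists of a pretriangulated dg category $\cA$, such that $\cT=H^0(\cA)$ is Hom-finite and idempotent complete, and a basic $d$-cluster tilting object $M$ of $\cT$. We attach to it the dg algebra
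$$P(\cA,M)=\tau_{\geq1-d}\,\tau_{\leq0}\,\cA(M,M),$$
whose total cohomology is finite-dimensional. The pair is \emph{reduced} if this cohomology algebra has no direct factor $k$. The condition only excludes semisimple direct factors of $\cT$. Our main theorem is the following.

\begin{thm}[cf. Theorem \ref{main}]\label{A}
The assignment $(\cA,M)\mapsto P(\cA,M)$ is a bijection between the following.

(a) Equivalence classes of reduced $d$-cluster tilting pairs.

(b) Quasi-isomorphism classes of dg algebras $P$ with finite-dimensional cohomology in degrees $1-d,\dots,0$, such that $H^0(P)$ is basic and the truncated Yoneda algebra $\bigoplus_{i=0}^{d+1}\Ext^i_P(S,S)$ of $S=H^0(P)/\rad H^0(P)$ is Frobenius of degree $d+1$.
\end{thm}

The inverse map is explicit. Take a minimal model of $P$, discard the generators of degree less than $-d$, and form the cluster category of the resulting dg algebra.

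When $d=2$, or more generally when small negative extensions vanish, the classification can be stated with ordinary bimodules. Let $(-)^\vee=\Hom_{\Lambda^e}(-,\Lambda^e)$. A \emph{self-dual resolution} of length $d+1$ of $\Lambda$ is a complex $X=(X_{d+1}\to\cdots\to X_0)$ of finitely generated projective bimodules such that
\begin{itemize}
\item $X$ and $X^\vee[d+1]$ have no homology in degrees $1,\dots,d-1$;
\item $H_0(X)\cong\Lambda$, and $H_0(X^\vee[d+1])$ is an invertible bimodule.
\end{itemize}
For selfinjective $\Lambda$ these are just the sequences \eqref{periodic}. In general $X$ may have homology in degree $d$.

\begin{thm}[cf. Theorem \ref{selfdual}]\label{B}
Let $d\geq2$ and let $\Lambda$ be a basic algebra with no direct factor $k$. The $d$-cluster tilting pairs with $\End_\cT(M)\cong\Lambda$ and $\cT(M,\Sigma^{-i}M)=0$ for $0<i<d-1$ are classified by the self-dual resolutions of $\Lambda$ of length $d+1$, up to homotopy equivalence and automorphisms of $\Lambda$.
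\end{thm}

For $d=2$ the vanishing condition is empty, so all $2$-cluster tilting objects are covered. It follows that $\Lambda$ is the endomorphism algebra of a $2$-cluster tilting object in a Hom-finite algebraic triangulated category if and only if $\Tr\Omega\Lambda\cong\Omega I$ in the stable category of bimodules, for some invertible bimodule $I$ (Corollary \ref{criterion}). We also show that every reduced $2$-cluster tilting pair, in any characteristic, comes from a quiver with a twisted potential (Proposition \ref{twisted}).

An algebra has at most one periodic resolution of a given length, but it can have many self-dual resolutions. This leads to a negative answer to the question above, already at the level of triangulated categories.

\begin{thm}[cf. Theorem \ref{example}]\label{C}
Over $\mathbb{C}$ there is a quiver with potentials $W_\lambda$, $\lambda\in\mathbb{C}^\times$, which all have the same Jacobian algebra, of dimension $80$, and whose generalized cluster categories fall into uncountably many triangle equivalence classes.
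\end{thm}

In particular, for $d=2$ the truncation in Theorem \ref{A} cannot be shortened.

Our proofs do not use \cite{Mu} or \cite{JM}, and over algebraically closed fields they give a short new proof of the correspondence found there. The passage between cluster tilting objects and connective dg algebras of global dimension $d+1$ is known in various settings, by work of Tabuada \cite{T}, Amiot \cite{Am2}, Guo \cite{G}, Iyama--Yang \cite{IYa} and Kalck--Yang \cite{KY}. We prove the version that we need by their methods. The new point is that such a dg algebra is the $d$-skeleton of the minimal model of its own truncation. The reason is that the top degree of a Frobenius algebra is spanned by products of lower degrees.

The paper is organized as follows. Section 2 collects facts on cluster tilting objects and connective dg algebras. In Section 3 we prove Theorems \ref{A} and \ref{B}. Section 4 treats quasi-periodic algebras, hereditary algebras and twisted potentials. In Section 5 we construct the examples of Theorem \ref{C}.

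\section{Definitions and preliminaries}

We write $D=\Hom_k(-,k)$ and $H_i=H^{-i}$. Modules are right modules unless we say otherwise, and paths are composed from left to right. Tensor products of dg modules are derived. Morphisms of dg algebras are taken in the homotopy category.

Let $\cT$ be a Hom-finite idempotent complete triangulated category. An object $M$ is \emph{$d$-rigid} if $\cT(M,\Sigma^iM)=0$ for $0<i<d$. It is \emph{$d$-cluster tilting} if $\add M$ equals both
$$\{X\mid\cT(M,\Sigma^iX)=0\text{ for }0<i<d\}\quad\text{and}\quad\{X\mid\cT(X,\Sigma^iM)=0\text{ for }0<i<d\}.$$
Two $d$-cluster tilting pairs are \emph{equivalent} if a zigzag of quasi-equivalences matches their distinguished objects.

\begin{lem}[\cite{IY}; see also {\cite[Section 4.2]{L}}]\label{ct}
Let $M$ be $d$-rigid and put $\cM=\add M$. Then $\cM*\Sigma\cM*\cdots*\Sigma^{d-1}\cM$ is closed under direct summands, and it equals $\cT$ if and only if $M$ is $d$-cluster tilting. In that case each object $X_0$ admits triangles $X_{j+1}\to B_j\to X_j\to\Sigma X_{j+1}$, where $B_j\to X_j$ is a right $\cM$-approximation and $X_{d-1}\in\cM$.
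\end{lem}

We call a dg algebra $A$ \emph{connective} if $H^i(A)=0$ for $i>0$ and, in addition, $\Lambda=H^0(A)$ is finite-dimensional and basic. We put
$$S=\Lambda/\rad\Lambda=S_1\oplus\cdots\oplus S_n,\qquad E(A)=\bigoplus_{i\geq0}\Ext^i_A(S,S).$$
We denote by $\per A$ the category of perfect modules, and by $\pvd A$ the category of modules with finite-dimensional total cohomology.

Two standard facts will be used freely. First, if $X\neq0$ has cohomology bounded above, then $\RHom_A(X,S)\neq0$ and $X\otimes_AS\neq0$ (Nakayama's lemma). Second, for a perfect module $X$ and $\cP=\add A$, the following are equivalent:
\begin{itemize}
\item $X\in\cP[a]*\cP[a+1]*\cdots*\cP[b]$;
\item $\Ext^j_A(X,S)=0$ for $j\notin[a,b]$;
\item $X$ has cohomology in degrees $\leq-a$, and $\RHom_A(X,A)$ in degrees $\leq b$.
\end{itemize}

A finite-dimensional graded algebra $E=E^0\oplus\cdots\oplus E^m$ is \emph{Frobenius of degree $m$} if there is a linear form $\omega$ on $E^m$ such that all the pairings
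\begin{equation}\label{pairing}
E^j\times E^{m-j}\to k,\qquad(y,x)\mapsto\omega(yx),
\end{equation}
are perfect.

\begin{lem}\label{conn}
Let $f\colon A\to B$ be a morphism of connective dg algebras which is bijective on $H^0$.

(a) If the cone of $f$ has cohomology in degrees $\leq-d-1$, then $E^i(B)\to E^i(A)$ is bijective for $i\leq d$ and injective for $i=d+1$.

(b) If $E(B)\to E(A)$ is bijective, then $f$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Let $C$ be the cone of $f$, and let $F$ be the fibre of the map of $B$-modules $S\otimes_AB\to S$. This map is left inverse to $S\to S\otimes_AB$, so $F\cong S\otimes_AC$ as a complex. There is a triangle
$$\RHom_B(S,S)\to\RHom_A(S,S)\to\RHom_B(F,S)\to.$$
In (a), the third term has cohomology in degrees $\geq d+1$. In (b) it vanishes, so $F=0$ and then $C=0$ by Nakayama's lemma.
\end{proof}

Let $P$ be connective with finite-dimensional total cohomology. Then $P$ is quasi-isomorphic to a finite-dimensional dg algebra \cite{RS}. By adjoining minimal sets of generators degree by degree, one obtains a \emph{minimal model} $(\widehat T_SV,\partial)$ of $P$; see \cite{VdB}. Here $V=\bigoplus_{i\geq0}V^{-i}$ is a graded $S$-bimodule with finite-dimensional components, the tensor algebra is completed in each degree, and $\partial$ is continuous and maps $V$ to tensors of length at least $2$. For degree reasons
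$$\Gamma=\widehat T_S(V^0\oplus V^{-1}\oplus\cdots\oplus V^{-d})$$
is a dg subalgebra. We call it a \emph{skeleton} of $P$.

\begin{lem}\label{skeleton}
The morphism $\Gamma\to P$ is bijective on $H^i$ for $i>-d$. The simple left and right $\Gamma$-modules are perfect, and $E(\Gamma)=E(P)/E^{>d+1}(P)$.
\end{lem}

\begin{proof}
The algebras $\Gamma$ and $\widehat T_SV$ coincide in degrees $\geq-d$, which gives the first claim. The augmentation ideal of $\widehat T_SV$ is the semifree module $V\otimes_S\widehat T_SV$. Hence $S$ has a minimal semifree resolution with generators $S\oplus V[1]$. The resolution over $\Gamma$ is obtained by replacing $V$ with the finite-dimensional bimodule $V^{\geq-d}$. The same holds for left modules.
\end{proof}

Finally we recall the theory of Postnikov towers of dg algebras.

\begin{lem}[\cite{DS}, {\cite[Section 7.4]{Lu}}]\label{post}
(a) Let $A$ be connective and $m\geq1$. A morphism $B\to\tau_{\geq1-m}A$ lifts to $\tau_{\geq-m}A$ whenever $\HH^{m+2}(B,H^{-m}(A))=0$.

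(b) Let $d\geq2$. The dg algebras $P$ whose cohomology is $\Lambda$ in degree $0$, a bimodule $K$ in degree $1-d$, and zero otherwise, are classified by the isomorphism classes of triples $(\Lambda,K,\kappa)$ with $\kappa\in\Ext^{d+1}_{\Lambda^e}(\Lambda,K)$. The complex of bimodules $\tau_{\geq-d}(\Lambda\otimes_P\Lambda)$ has homology $H_0=\Lambda$ and $H_d=K$, and $\kappa$ is, up to sign, its connecting morphism $\Lambda\to K[d+1]$.
\end{lem}

\section{Truncations and cluster tilting objects}

\subsection{Regular dg algebras}

\begin{defn}
A connective dg algebra $\Gamma$ is \emph{regular} if $S$ is perfect and $E(\Gamma)$ is Frobenius of degree $d+1$.
\end{defn}

We put $X^*=\RHom_\Gamma(X,\Gamma)$ and $S^\dagger=S^*[d+1]$.

\begin{lem}\label{reg}
Let $\Gamma$ be connective and suppose that $S$ is perfect. Put $E=E(\Gamma)$.

(a) We have $\pvd\Gamma\subseteq\per\Gamma$. Perfect modules have finite-dimensional cohomology in each degree, and their truncations are perfect.

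(b) Morphisms $f\colon S^\dagger\to DS$ of left modules correspond bijectively to linear forms $\omega$ on $E^{d+1}$. The map $H_j(S\otimes_\Gamma f)$ is, up to sign, the map $E^{d+1-j}\to DE^j$ given by \eqref{pairing}.

(c) $\Gamma$ is regular if and only if $S^\dagger\cong DS$.
\end{lem}

\begin{proof}
(a) The simple modules generate $\pvd\Gamma$. The top cohomology of a perfect module is finitely generated over $\Lambda$, hence finite-dimensional. Removing it leaves a perfect module, and we continue by induction.

(b) There are isomorphisms $X\otimes_\Gamma S^\dagger\cong\RHom_\Gamma(S,X)[d+1]$ and $D(X\otimes_\Gamma DS)\cong\RHom_\Gamma(X,S)$, natural in $X$. By adjunction,
$$\Hom(S^\dagger,DS)=DH^0(S\otimes_\Gamma S^\dagger)=DE^{d+1}.$$
The description of $H_j(S\otimes_\Gamma f)$ follows from naturality with respect to the morphisms $y\colon S\to S[j]$.

(c) By Nakayama's lemma, $f$ is invertible if and only if $S\otimes_\Gamma f$ is. Now apply (b).
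\end{proof}

Thus, if $\Gamma$ is regular, the simple left modules are also perfect. On either side, $(-)^*$ takes a simple module placed in degree $j$ to a simple module placed in degree $d+1-j$. We put
$$\cC(\Gamma)=\per\Gamma/\pvd\Gamma,$$
and enhance it by the dg quotient $\cC_{\mathrm{dg}}(\Gamma)$.

\begin{prop}\label{toT}
If $\Gamma$ is regular, then $(\cC_{\mathrm{dg}}(\Gamma),\Gamma)$ is a $d$-cluster tilting pair, and $\tau_{\leq0}\,\cC_{\mathrm{dg}}(\Gamma)(\Gamma,\Gamma)\cong\Gamma$.
\end{prop}

\begin{proof}
Write $\cC=\cC(\Gamma)$ and $\cP=\add\Gamma$. For perfect $X$, the space $\cC(\Gamma,X)$ is the colimit of the spaces $\Hom(\tau_{\leq-m}\Gamma,X)$. The module $\tau_{>-m}\Gamma$ is an iterated extension of modules $S_i[j]$ with $j\geq0$, and $\Hom(S_i[j],\Gamma[l])=0$ for $l\leq d$. Therefore
\begin{equation}\label{homs}
\cC(\Gamma,X)=H^0(X)\qquad\text{if }X\in\cP[a]*\cdots*\cP[d-1]\text{ for some }a.
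\end{equation}
In particular $\cC(\Gamma,\Sigma^i\Gamma)=H^i(\Gamma)$ for $i<d$. This gives the last assertion and shows that $\Gamma$ is $d$-rigid.

Let $X$ be any perfect module. Put $X_1=\tau_{\leq0}X$, $Y=\tau_{\geq d}(X_1^*)$ and $X_2=(\tau_{\leq d-1}(X_1^*))^*$. There is a triangle $Y^*\to X_1\to X_2\to Y^*[1]$, and $Y^*$ has finite-dimensional cohomology in degrees $\leq1$. So $X\cong X_2$ in $\cC$, the cohomology of $X_2$ lies in degrees $\leq0$, and that of $X_2^*$ in degrees $\leq d-1$. Hence every object of $\cC$ is isomorphic to an object of $\cP*\cdots*\cP[d-1]$.

By \eqref{homs}, $\cC(\Gamma,X)$ is finite-dimensional for all $X$. As $\Gamma$ generates $\cC$, the category is Hom-finite. Lemma \ref{ct}, applied in the idempotent completion, shows that $\cC$ is idempotent complete and that $\Gamma$ is $d$-cluster tilting.
\end{proof}

\begin{prop}\label{toG}
Let $(\cA,M)$ be a $d$-cluster tilting pair. Then $\Gamma=\tau_{\leq0}\cA(M,M)$ is regular, and $(\cA,M)$ is equivalent to $(\cC_{\mathrm{dg}}(\Gamma),\Gamma)$.
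\end{prop}

\begin{proof}
Put $R=\cA(M,M)$. Since $M$ generates $\cT$, we may identify $\cT$ with $\per R$. For $X\in\cT$, let $GX$ be the $\Gamma$-module $\tau_{\leq0}X$. The approximation triangles of Lemma \ref{ct} give triangles $GX_{j+1}\to GB_j\to GX_j$, because $H^0(B_j)\to H^0(X_j)$ is onto. By induction, $GX\in\cP*\cdots*\cP[d-1]$ and the natural map $GX\otimes_\Gamma R\to X$ is invertible.

Let $M_i$ be an indecomposable summand of $M$. Choose a right almost split map $B\to M_i$ in $\add M$ and a triangle $X\to B\to M_i\to\Sigma X$. The cone $Z$ of $GB\to GM_i$ has $H^0(Z)=S_i$ and $\tau_{\leq-1}Z=(GX)[1]$. Consequently
$$S_i\in\cP*\cdots*\cP[d+1]\qquad\text{and}\qquad S_i\otimes_\Gamma R=0.$$
The first statement shows that $S_i^*$ has cohomology in degrees $\leq d+1$. The second gives $\RHom_\Gamma(S_i,R)=0$. As $M$ is $d$-rigid, the cone of $\Gamma\to R$ is $\tau_{\geq d}R$. So $S_i^*=\RHom_\Gamma(S_i,\tau_{\geq d}R)[-1]$ has cohomology in degrees $\geq d+1$.

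Thus $(-)^*[d+1]$ sends finite-dimensional right $\Lambda$-modules to finite-dimensional left $\Lambda$-modules. By symmetry it also sends left modules to right modules. It is therefore a duality between these abelian categories, and it matches their simple objects. By Lemma \ref{reg}(c), $\Gamma$ is regular.

The functor $-\otimes_\Gamma R$ kills $\pvd\Gamma$, so it induces a quasi-functor $\cC_{\mathrm{dg}}(\Gamma)\to\cA$ sending $\Gamma$ to $M$. For $X\in\cP*\cdots*\cP[d-1]$, the cone $X\otimes_\Gamma\tau_{\geq d}R$ of $X\to X\otimes_\Gamma R$ has cohomology in positive degrees. By \eqref{homs}, the map $\cC(\Gamma,X)\to\cT(M,X\otimes_\Gamma R)$ is bijective. Such objects $X$ exhaust $\cC(\Gamma)$, and $\Gamma$ and $M$ are generators. Hence the quasi-functor is a quasi-equivalence.
\end{proof}

\subsection{The correspondence}

By the last two propositions, $d$-cluster tilting pairs correspond bijectively to regular dg algebras. We now compare a regular dg algebra with its truncation.

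\begin{lem}\label{key}
Let $\Gamma$ be regular and $P=\tau_{\geq1-d}\Gamma$. If $H^*(P)$ has no direct factor $k$, then $E^i(P)\to E^i(\Gamma)$ is bijective for all $i\leq d+1$.
\end{lem}

\begin{proof}
Put $E=E(\Gamma)$. The map in question is a morphism of algebras. By Lemma \ref{conn}(a), it suffices to show that $E^{d+1}$ is spanned by products of elements whose degrees lie in $[1,d]$.

Let $e_1,\dots,e_n$ be the primitive idempotents of $E^0$. Each $e_iE^{d+1}$ is one-dimensional. If $e_iE^j\neq0$ for some $j\in[1,d]$, then $e_iE^{d+1}=e_iE^jE^{d+1-j}$, because \eqref{pairing} is perfect.

Suppose instead that $e_iE^j=0$ for all $j\in[1,d]$. Let $\nu$ be the Nakayama automorphism of $E$, defined by $\omega(xy)=\omega(y\nu(x))$. It preserves degrees. The spaces $e_iE^j$ and $E^{d+1-j}\nu(e_i)$ are dual, so $E^j\nu(e_i)=0$ for all $j\in[1,d]$. Applying $\nu^{-1}$, we get $E^je_i=0$ for these $j$. Thus the minimal resolutions of the simple right and left modules at $i$ have no generators in homological degrees $1,\dots,d$. It follows that $e_iH^*(P)=ke_i=H^*(P)e_i$. This is a direct factor $k$, contrary to assumption.
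\end{proof}

\begin{thm}\label{main}
The assignment $(\cA,M)\mapsto P(\cA,M)$ is a bijection between the following.

(a) Equivalence classes of reduced $d$-cluster tilting pairs.

(b) Quasi-isomorphism classes of connective dg algebras $P$, with finite-dimensional cohomology in degrees $1-d,\dots,0$, such that $E(P)/E^{>d+1}(P)$ is Frobenius of degree $d+1$.

The inverse sends $P$ to $(\cC_{\mathrm{dg}}(\Gamma),\Gamma)$, where $\Gamma$ is any skeleton of $P$.
\end{thm}

\begin{proof}
The assignment is well defined by Proposition \ref{toG} and Lemma \ref{key}.

Let $P$ be as in (b) and let $\Gamma$ be a skeleton of $P$. By Lemma \ref{skeleton}, $\Gamma$ is regular and $\tau_{\geq1-d}\Gamma\cong P$. The algebra $H^*(P)$ has no direct factor $k$, since the corresponding simple module would satisfy $\Ext_P^{d+1}(S_i,S)=0$. By Proposition \ref{toT}, the assignment is onto.

For injectivity, let $\Gamma$ and $\Gamma'$ be the regular dg algebras of two reduced pairs with the same truncation $P$. Every finite-dimensional $\Lambda$-bimodule $N$ is filtered by bimodules of the form $\Hom_k(S_a,S_b)$, and
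$$\HH^j(\Gamma,\Hom_k(S_a,S_b))=\Ext^j_\Gamma(S_a,S_b).$$
Hence $\HH^j(\Gamma,N)=0$ for $j\geq d+2$. By Lemma \ref{post}(a), the morphism $\Gamma\to P=\tau_{\geq1-d}\Gamma'$ lifts successively to $\tau_{\geq-m}\Gamma'$ for all $m\geq d$. Since $\Gamma'$ is the homotopy limit of its Postnikov tower, we obtain a morphism $f\colon\Gamma\to\Gamma'$ over $P$.

Consider the maps $E^i(P)\to E^i(\Gamma')\to E^i(\Gamma)$. For $i\leq d+1$, the first map and the composite are bijective by Lemma \ref{key}. For $i>d+1$, the last two terms vanish. So $E(\Gamma')\to E(\Gamma)$ is bijective, and $f$ is a quasi-isomorphism by Lemma \ref{conn}(b). The two pairs are equivalent by Proposition \ref{toG}.
\end{proof}

Together with Lemma \ref{post}(b), the theorem gives the following.

\begin{cor}
A reduced $2$-cluster tilting pair is determined by the algebra $\Lambda=\End_\cT(M)$, the bimodule $K=\cT(M,\Sigma^{-1}M)$ and one class $\kappa\in\HH^3(\Lambda,K)$.
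\end{cor}

\subsection{Self-dual resolutions}

In this subsection $d\geq2$, and $\Lambda$ is a basic algebra with no direct factor $k$. For a complex of bimodules $X$ we put $X'=X^\vee[d+1]$.

\begin{lem}\label{onesided}
Let $U=(U_{d+1}\to\cdots\to U_0)$ be a complex of finitely generated projective bimodules. The following are equivalent.

(a) $H_0(U)$ is invertible and $H_j(U)=0$ for $0<j<d$.

(b) For each simple left module $L$, the complex $U\otimes_\Lambda L$ has $H_j=0$ for $0<j<d$, and $L\mapsto H_0(U\otimes_\Lambda L)$ permutes the simple left modules. The same holds for right modules.
\end{lem}

\begin{proof}
Put $I=H_0(U)$. If (a) holds, then $I$ is projective on each side. So $U$ splits on each side as the sum of $I$ and a complex in homological degrees $\geq d$, and (b) follows.

Assume (b). The space $\Tor_1^\Lambda(I,L)$ is a quotient of $H_1(U\otimes_\Lambda L)=0$. Hence $I$ is right projective, and it splits off $U$ as a right module. Nakayama's lemma now gives $H_j(U)=0$ for $j=1,\dots,d-1$ in turn. Each $I\otimes_\Lambda L$ is one-dimensional, so $I\cong\Lambda$ as a right module. Likewise $I\cong\Lambda$ as a left module. The left action therefore defines an injective, hence bijective, map $\Lambda\to\End(I_\Lambda)\cong\Lambda$. Thus $I$ is invertible.
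\end{proof}

\begin{thm}\label{selfdual}
There is a bijection between the following.

(a) Equivalence classes of $d$-cluster tilting pairs with $\End_\cT(M)\cong\Lambda$ and $\cT(M,\Sigma^{-i}M)=0$ for $0<i<d-1$.

(b) Self-dual resolutions of $\Lambda$ of length $d+1$, up to homotopy equivalence and automorphisms of $\Lambda$.

It sends a pair to $\Lambda\otimes_\Gamma\Lambda$, where $\Gamma=\tau_{\leq0}\cA(M,M)$.
\end{thm}

\begin{proof}
Let $Z$ be a complex of bimodules whose homology is finite-dimensional in each degree and lies in degrees $\geq0$. We denote by $\sk Z$ the part in homological degrees $\leq d+1$ of its minimal projective resolution. Call $Z$ \emph{short} if $H_0(Z)\cong\Lambda$ and $H_j(Z)=0$ for $j\neq0,d$.

\emph{Step 1. If $X$ is a self-dual resolution and $Z=\tau_{\geq-d}X$, then $X\simeq\sk Z$.}

We may assume that $X$ is minimal. It agrees with the minimal resolution of $Z$ up to degree $d$. It is therefore the direct sum of $\sk Z$ and a complex $U[d+1]$, with $U$ a projective bimodule. Then $U^\vee$ is a summand of the invertible bimodule $H_0(X')$. As $\Lambda$ has no separable block, $U=0$.

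\emph{Step 2. Let $P$ be as in Lemma \ref{post}(b), with $K$ finite-dimensional. Put $Y=\Lambda\otimes_P\Lambda$ and $Z=\tau_{\geq-d}Y$, and let $\Gamma$ be a skeleton of $P$. Then $\Lambda\otimes_\Gamma\Lambda\simeq\sk Z$.}

Apply $\Lambda\otimes_P-$ to the triangle $K[d-1]\to P\to\Lambda$. This gives $Y\cong\Lambda\oplus(Y\otimes_\Lambda K)[d]$ as a complex. In particular $H_j(Y)=0$ for $0<j<d$. Since $\Lambda$ splits off $Y$ on each side and $d\geq2$, we get $H_{d+1}(Y)=H_1(Y\otimes_\Lambda K)=0$. Hence $\sk Y\simeq\sk Z$.

Now apply $S\otimes_\Lambda-\otimes_\Lambda S$ to the map $\Lambda\otimes_\Gamma\Lambda\to Y$. In homology, the result is dual to $E(P)\to E(\Gamma)$. By Lemma \ref{skeleton}, the map identifies the minimal resolution of $\Lambda\otimes_\Gamma\Lambda$ with $\sk Y$.

\emph{Step 3. In the situation of Step 2, $\Gamma$ is regular if and only if $X=\sk Z$ is a self-dual resolution.}

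We already know that $H_0(X)=\Lambda$ and $H_j(X)=0$ for $0<j<d$. Since $S_i$ is perfect over $\Gamma$, we have
\begin{equation}\label{dual}
X'\otimes_\Lambda DS_i\cong\Hom_\Lambda(S_i\otimes_\Lambda X,\Lambda)[d+1]\cong\Lambda\otimes_\Gamma S_i^*[d+1],
\end{equation}
and similarly on the other side. If $\Gamma$ is regular, the right-hand side is $\Lambda\otimes_\Gamma L=X\otimes_\Lambda L$ for a simple left module $L$, and each $L$ occurs once. By Lemma \ref{onesided}, $X$ is self-dual.

Conversely, let $X$ be self-dual and put $E=E(\Gamma)$. The module $S^\dagger$ has cohomology in degrees $\leq0$, and $H^0(S^\dagger)\cong DS$ by \eqref{dual}. Let $f\colon S^\dagger\to DS$ be the truncation map, and let $\omega$ be the corresponding form. The complexes
$$\Lambda\otimes_\Gamma S^\dagger=X'\otimes_\Lambda DS\qquad\text{and}\qquad\Lambda\otimes_\Gamma DS=X\otimes_\Lambda DS$$
are minimal complexes of projective modules, exact in degrees $1,\dots,d-1$. Up to degree $d-1$, both are therefore the minimal projective resolution of $DS$. The map $\Lambda\otimes_\Gamma f$ is invertible on $H_0$, so it is invertible in these degrees. By Lemma \ref{reg}(b), $\omega$ pairs $E^j\times E^{d+1-j}$ perfectly for $j\leq d-1$.

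The same argument for left modules gives a form $\omega'$ which pairs $E^{d+1-j}\times E^j$ perfectly for $j\leq d-1$, and in particular for $j=0,1$. The case $j=0$ for $\omega$ shows that $\omega'=\omega(s\,\cdot\,)$ for some $s\in E^0$. The case $j=0$ for $\omega'$ then shows that $s$ is a unit. So $\omega$ also pairs $E^{d+1}\times E^0$ and $E^d\times E^1$ perfectly, and $\Gamma$ is regular.

\emph{Step 4.} The pairs in (a) are reduced. By Theorem \ref{main}, they correspond to those $P$ as in Step 2 whose skeleton is regular. By Lemma \ref{post}(b), the dg algebras $P$ of Step 2 correspond to the short complexes $Z$, up to automorphisms of $\Lambda$. By Step 3, the skeleton is regular exactly when $\sk Z$ is self-dual. Finally, Step 1 shows that $Z\mapsto\sk Z$ and $X\mapsto\tau_{\geq-d}X$ are inverse bijections between these complexes $Z$ and the self-dual resolutions.
\end{proof}

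\section{First examples}

\subsection{Quasi-periodic algebras}

Let $d\geq2$, and let $\Lambda$ be basic and selfinjective with no direct factor $k$. Then $(-)^\vee$ is exact and preserves invertible bimodules. A self-dual resolution $X$ therefore satisfies $H_d(X)=H_1(X')^\vee=0$, and $H_{d+1}(X)=H_0(X')^\vee$ is invertible. So $X$ is a sequence \eqref{periodic}. Conversely, every sequence \eqref{periodic} is a self-dual resolution. By Step 1 above, $X\simeq\sk\Lambda$. We obtain the following form of the theorem of Jasso and Muro.

\begin{cor}[\cite{JM}]
There is a $d$-cluster tilting pair with $\End_\cT(M)\cong\Lambda$ and $\Sigma^dM\cong M$ if and only if $\Lambda$ admits a sequence \eqref{periodic}. The pair is unique up to equivalence.
\end{cor}

\begin{proof}
If $\Sigma^dM\cong M$, then $\cT(M,\Sigma^{-i}M)=0$ for $0<i<d$, so Theorem \ref{selfdual} applies. Conversely, the pair attached to \eqref{periodic} has $K=H_d(X)=0$. Thus $\cT(M,\Sigma^{i-d}M)=0$ for $0<i<d$, which means that $\Sigma^{-d}M\in\add M$.
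\end{proof}

By \cite{GKO}, $\proj\Lambda\simeq\add M$ is then $(d+2)$-angulated, which recovers the existence of a $(d+2)$-angulation proved in \cite{L}. For $d=1$ we have $P(\cA,M)=\Lambda$, and Theorem \ref{main} contains Muro's uniqueness theorem \cite{Mu} for reduced pairs.

\subsection{Endomorphism algebras of $2$-cluster tilting objects}

Here $\Omega$ and $\Tr$ denote the syzygy and the transpose of bimodules.

\begin{cor}\label{criterion}
A basic algebra $\Lambda$ is the endomorphism algebra of a $2$-cluster tilting object in a Hom-finite idempotent complete algebraic triangulated category if and only if $\Tr\Omega\Lambda$ is stably isomorphic to $\Omega I$ for some invertible bimodule $I$.
\end{cor}

\begin{proof}
Direct factors $k$ affect neither condition, so we assume that there are none. If $X$ is a self-dual resolution of length $3$ and $I=H_0(X')$, then the cokernel of $X_1^\vee\to X_2^\vee$ is the kernel of $X_3^\vee\to I$. This is the required stable isomorphism.

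Conversely, take an exact sequence $X_2\to X_1\to X_0\to\Lambda\to0$ and a surjection $U\to I$, with $X_i$ and $U$ projective. Add projective summands to $X_2$ and $U$, mapping them to zero, so that the cokernel of $X_1^\vee\to X_2^\vee$ becomes isomorphic to the kernel of $U\to I$. Dualizing the resulting map $X_2^\vee\to U$ completes $X$ to a self-dual resolution with $X_3=U^\vee$. Now apply Theorem \ref{selfdual}.
\end{proof}

Suppose that $\Lambda$ is hereditary with no direct factor $k$. Then $\Omega\Lambda$ is projective, so the map $X_2\to X_1$ in a minimal self-dual resolution is zero. Hence $X=X(\Lambda)\oplus X(I)^\vee[3]$, where $X(I)$ denotes the minimal projective resolution of an invertible bimodule $I$. Every $I$ occurs. So the $2$-cluster tilting pairs with endomorphism algebra $\Lambda$ are classified by the conjugacy classes of its Picard group. This is a recognition theorem in the spirit of \cite{KR} which needs no Calabi--Yau hypothesis.

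\subsection{Twisted potentials}

Let $Q$ be a finite quiver, and let $\theta$ be a continuous automorphism of its completed path algebra which induces a permutation $\pi$ of the vertices. A \emph{twisted potential} assigns to each arrow $a\colon i\to j$ a series $r_a$ in the paths from $j$ to $\pi(i)$ of length at least $2$, so that
$$\sum_aa\,r_a=\sum_ar_a\,\theta(a).$$
Adjoin generators $a^*\colon j\to\pi(i)$ of degree $-1$ and $t_i\colon i\to\pi(i)$ of degree $-2$, and put $t=\sum t_i$. The formulas
$$\partial a^*=r_a,\qquad\partial t=\sum_a\bigl(aa^*-a^*\theta(a)\bigr)$$
define a complete dg algebra $\Gamma(Q,\theta,r)$. For $\theta=1$ in characteristic zero, these are the Ginzburg dg algebras of reduced potentials. Compare the generalized Jacobian algebras of \cite{BHS}.

\begin{prop}\label{twisted}
Let $d=2$. If $H^0(\Gamma(Q,\theta,r))$ is finite-dimensional, then $\Gamma(Q,\theta,r)$ is regular. Every reduced $2$-cluster tilting pair arises from a dg algebra of this form.
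\end{prop}

\begin{proof}
Let $\Gamma=(\widehat T_SV,\partial)$ be minimal, with $V$ finite-dimensional in degrees $0,-1,-2$. The quadratic part of $\partial$ is dual, up to signs, to the product of $E(\Gamma)$. So $E(\Gamma)$ is Frobenius of degree $3$ exactly when $V^{-2}$ has a basis $t_i\colon i\to\pi(i)$, for a permutation $\pi$, and the components of $\partial t$ in $V^0\otimes V^{-1}$ and $V^{-1}\otimes V^0$ are nondegenerate. This proves the first claim.

For the second, we may assume by Theorem \ref{main} that $\Gamma$ is a regular skeleton. In suitable bases, $\partial t$ is $\sum(aa^*-a^*\theta(a))$ plus terms of length at least $3$, where $\theta$ is linear and invertible. Each extra term contains exactly one starred letter. A term $b^*v$ can be absorbed in $\theta(b)$. A term $aub^*v$ is removed by taking $a^*+ub^*v$ as a new generator in place of $a^*$. Apart from longer terms, this creates only terms of the same length with fewer letters before the starred one. So each length is cleared in finitely many steps, and the process converges. Finally put $r_a=\partial a^*$ and use $\partial^2t=0$.
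\end{proof}

Amiot's conjecture \cite{Am3} asks whether an untwisted potential suffices when the category is $2$-Calabi--Yau and $\operatorname{char}k=0$. This is known in the presence of a suitable Calabi--Yau structure on the enhancement \cite{KL}. We do not settle the general case.

\section{More examples}

In this section $\operatorname{char}k=0$. We join two copies of a periodic algebra of quaternion type by an arrow, and rescale the potential of one copy. The idea of rescaling one of two summands comes from an example of Gaffney and Hauser for commutative singularities \cite{GH}.

\subsection{The quaternion algebra}

Let $W(x,y)=\frac13x^3+\frac13y^3-\frac12xyxy$. Its Jacobian algebra is
$$B=k\langle\!\langle x,y\rangle\!\rangle/(x^2-yxy,\ y^2-xyx).$$
We have $x^2y=yxy^2=y(x^2y)x$, so $x^2y=0$ by completeness. Similarly $yx^2=y^2x=xy^2=0$. This is the well-known local algebra of quaternion type, with basis $1,x,y,xy,yx,xyx,yxy,xyxy$. We denote its radical by $J$.

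\begin{lem}\label{aut}
Up to interchanging $x$ and $y$, every automorphism $\phi$ of $B$ satisfies $\phi(x)\equiv\alpha x$ and $\phi(y)\equiv\beta y$ modulo $J^2$, where $\alpha^3=\beta^3=1$.
\end{lem}

\begin{proof}
The squares of $\phi(x)$ and $\phi(y)$ lie in $J^3$. So, up to interchanging $x$ and $y$, we have $\phi(x)=\alpha x+u$ and $\phi(y)=\beta y+u'$ with $u,u'\in J^2$ and $\alpha\beta\neq0$. Modulo $J^4$, the element $xu+ux$ is a multiple of $xyx$. Comparing the coefficients of $yxy$ in $\phi(x)^2=\phi(y)\phi(x)\phi(y)$ gives $\alpha=\beta^2$. By symmetry $\beta=\alpha^2$.
\end{proof}

We shall use the matrices
$$p=\begin{pmatrix}x&y\end{pmatrix},\qquad N=\begin{pmatrix}x&-yx\\-xy&y\end{pmatrix},\qquad q=\begin{pmatrix}x\\y\end{pmatrix}.$$
In the free algebra, the entries of both $pN$ and $Nq$ are the two relations of $B$.

\subsection{Inequivalent categories with the same Jacobian algebra}

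Let $Q$ have vertices $1$ and $2$, loops $x_i,y_i$ at the vertex $i$, and one arrow $c\colon1\to2$. For $\lambda\in k^\times$ put
$$W_\lambda=W(x_1,y_1)+\lambda W(x_2,y_2).$$
The Jacobian ideal does not depend on $\lambda$. The Jacobian algebra $\Lambda$ has $e_i\Lambda e_i\cong B$, $e_1\Lambda e_2\cong B\otimes B$ and $e_2\Lambda e_1=0$, so its dimension is $80$.

Put $\lambda_1=1$ and $\lambda_2=\lambda$. The complete Ginzburg dg algebra $\Gamma_\lambda$ has differential
\begin{gather*}
\partial x_i^*=\lambda_i(x_i^2-y_ix_iy_i),\qquad\partial y_i^*=\lambda_i(y_i^2-x_iy_ix_i),\qquad\partial c^*=0,\\
\partial t_1=[x_1,x_1^*]+[y_1,y_1^*]+cc^*,\qquad\partial t_2=[x_2,x_2^*]+[y_2,y_2^*]-c^*c.
\end{gather*}
The generalized cluster category $\cT_\lambda=\cC(\Gamma_\lambda)$ is Hom-finite and $2$-Calabi--Yau \cite{Am2,KeY}. It has the $2$-cluster tilting object $M_\lambda=\Gamma_\lambda$, with endomorphism algebra $\Lambda$.

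\begin{thm}\label{example}
(a) If there is a $k$-linear triangle equivalence $F\colon\cT_\lambda\to\cT_\mu$ with $FM_\lambda\cong M_\mu$, then $\lambda=\mu$.

(b) For each $\mu$, there are at most countably many $\lambda$ such that $\cT_\lambda$ is triangle equivalent to $\cT_\mu$.
\end{thm}

\begin{proof}
(a) By \eqref{homs}, $\cT_\lambda(M_\lambda,\Sigma^{-1}M_\lambda)=H^{-1}(\Gamma_\lambda)$. Toda brackets of morphisms in $\add M_\lambda$ agree, up to a universal sign, with Massey products in $\Gamma_\lambda$. Let $p_i,N_i,q_i$ be the matrices $p,N,q$ at the vertex $i$. The product $\langle p_i,N_i,q_i\rangle$ consists of the classes of the cycles $p_ih'-hq_i$, where $\partial h=p_iN_i$ and $\partial h'=N_iq_i$. It contains the class of $\lambda_i^{-1}([x_i,x_i^*]+[y_i,y_i^*])$. The formulas for $\partial t_i$ give
\begin{equation}\label{toda}
-cc^*\in\langle p_1,N_1,q_1\rangle,\qquad\lambda^{-1}c^*c\in\langle p_2,N_2,q_2\rangle\qquad\text{in }H^{-1}(\Gamma_\lambda).
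\end{equation}

The equivalence $F$ induces an automorphism of $\Lambda$ and a compatible isomorphism $H^{-1}(\Gamma_\lambda)\to H^{-1}(\Gamma_\mu)$, and these preserve Massey products. Since $e_2\Lambda e_1=0\neq e_1\Lambda e_2$, we may assume that the automorphism fixes $e_1$ and $e_2$.

For $z\in\Gamma_\mu^{-1}$, let $z[w]$ denote the coefficient of the path $w$ in $z$. Define
$$\varphi_1(z)=z[cc^*]-z[x_1x_1^*],\qquad\varphi_2(z)=z[c^*c]+z[x_2x_2^*].$$
The terms of length at most $2$ in a boundary form a linear combination of $\partial t_1$ and $\partial t_2$, and both forms vanish on these. So $\varphi_1$ and $\varphi_2$ are defined on $H^{-1}(\Gamma_\mu)$.

Choose representatives in $\Gamma_\mu$ for the entries of $Fp_i$, $FN_i$ and $Fq_i$. Suppose first that $F$ does not interchange $x_i$ and $y_i$ in the sense of Lemma \ref{aut}. The linear parts of the three matrices are then
$$(\alpha x_i,\ \beta y_i),\qquad\operatorname{diag}(\alpha x_i,\beta y_i),\qquad(\alpha x_i,\ \beta y_i)^{\mathrm t},$$
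with $\alpha^3=\beta^3=1$. The differential raises length, and $\partial x_i^*$ and $\partial y_i^*$ begin with $\mu_ix_i^2$ and $\mu_iy_i^2$. Hence, for any choice of the nullhomotopies $h$ and $h'$, their entries have linear parts $\mu_i^{-1}\alpha^2x_i^*$ and $\mu_i^{-1}\beta^2y_i^*$. So every cycle defining $\langle Fp_i,FN_i,Fq_i\rangle$ has quadratic part
$$\mu_i^{-1}\bigl(\alpha^3[x_i,x_i^*]+\beta^3[y_i,y_i^*]\bigr)=\mu_i^{-1}\bigl([x_i,x_i^*]+[y_i,y_i^*]\bigr).$$
The last expression is symmetric in $x_i$ and $y_i$, so it also holds if $F$ interchanges them. Thus $\varphi_1$ takes the constant value $-1$ on $\langle Fp_1,FN_1,Fq_1\rangle$, and $\varphi_2$ takes the constant value $\mu^{-1}$ on $\langle Fp_2,FN_2,Fq_2\rangle$.

On the other hand, $Fc$ and $Fc^*$ are represented by $\gamma c$ and $\gamma^*c^*$ plus longer paths, for some scalars $\gamma$ and $\gamma^*$. Apply $F$ to \eqref{toda} and evaluate $\varphi_1$ and $\varphi_2$. We get
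$$-\gamma\gamma^*=-1,\qquad\lambda^{-1}\gamma\gamma^*=\mu^{-1}.$$
Therefore $\lambda=\mu$.

(b) A rigid object of $\cT_\mu$ is determined by its index, which lies in $K_0(\add M_\mu)\cong\mathbb{Z}^2$ \cite{DK}. So $\cT_\mu$ has at most countably many basic $2$-cluster tilting objects up to isomorphism. An equivalence $\cT_\lambda\to\cT_\mu$ sends $M_\lambda$ to one of them. By (a), each of them arises from at most one $\lambda$.
\end{proof}

For $k=\mathbb{C}$, part (b) gives Theorem \ref{C}.

\end{document}
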